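\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Ind}{\mathcal{I}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Jacobi curves and negative flag curvature]{Jacobi curves, Anosov flows and the existence of Finsler metrics of negative flag curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dur\'an and Vit\'orio expressed the flag curvature through Jacobi curves, and deduced that it is negative exactly when the horizontal distribution has negative twist. We prove that, on a closed manifold of any dimension, a Finsler metric for which \emph{some} Legendrian distribution has negative twist is a $C^{1,\alpha}$ limit of smooth metrics of negative flag curvature, for every $\alpha<1$. This fails in $C^2$. In particular, every closed manifold with an Anosov geodesic flow carries a Finsler metric of negative flag curvature.
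\end{abstract}

\maketitle

\section{Introduction}

The dynamical approach to Finsler geometry studies a metric through two objects on its unit co-sphere bundle $\Sigma$: the geodesic flow $\varphi_t$ and the vertical distribution. Pulling the second back by the first produces, in each contact plane, a curve of Lagrangian subspaces called the \emph{Jacobi curve}. Using the invariants of \cite{AD}, Dur\'an and Vit\'orio \cite[Theorem 3.12]{DV} expressed the flag curvature in terms of this curve. This led them to describe its sign by means of the following notion.

\begin{definition}
A Legendrian distribution $\mathcal L$ on $\Sigma$ has \emph{negative twist} if all the curves $t\mapsto {\rm d}\varphi_{-t}(\mathcal L_{\varphi_t v})$, $v\in\Sigma$, have negative definite Wronskian.
\end{definition}

By \cite[Proposition 5.3]{DV}, the flag curvature is negative if and only if the \emph{horizontal} distribution has negative twist. The horizontal distribution is built from the vertical one, so this is not a condition on the flow alone. We show that any other Legendrian distribution serves equally well, at the price of an arbitrarily small change of the metric.

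\begin{theorem}\label{main}
Let $(M,F)$ be a closed Finsler manifold of dimension at least two, and suppose that some Legendrian distribution on $\Sigma$ has negative twist. Then, for every $\alpha<1$, $F$ is a $C^{1,\alpha}$ limit of smooth Finsler metrics of negative flag curvature. If $F$ is reversible, these metrics can be taken reversible.
\end{theorem}

All Finsler metrics here are strongly convex, and norms of differences of metrics are taken on a fixed sphere bundle.

\subsection*{Anosov flows and Klingenberg's question.}
Negative curvature makes the geodesic flow Anosov. This is due to Anosov \cite{An} for Riemannian metrics and to Foulon \cite{Fo} for Finsler metrics; see \cite{AC} for a version in terms of Jacobi curves. The converse is false, since Gulliver \cite{Gu} constructed Riemannian metrics with Anosov geodesic flow and regions of positive curvature. The known characterizations of the Anosov property \cite{Eb,CI} are in terms of Jacobi fields. Klingenberg \cite{Kl} showed that manifolds with Anosov geodesic flow share many properties with negatively curved ones, and the question whether they carry some negatively curved metric goes back to his work.

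The hypothesis of Theorem \ref{main} is equivalent to the Anosov property (Proposition \ref{twist}). The Finsler form of the question therefore has a positive answer in every dimension.

\begin{corollary}\label{cor}
A closed manifold admits a Finsler metric of negative flag curvature if and only if it admits a Finsler metric with Anosov geodesic flow. Every Riemannian metric with Anosov geodesic flow on a closed manifold is a $C^{1,\alpha}$ limit of reversible Finsler metrics of negative flag curvature.
\end{corollary}

\subsection*{The order of approximation.}
Nonpositive flag curvature passes to $C^2$ limits (Proposition \ref{sharp}). By Gulliver's examples, $C^{1,\alpha}$ cannot be replaced by $C^2$ in either statement.

\subsection*{Convex integration for Jacobi curves.}
In an affine chart, the velocity of a Jacobi curve is a positive matrix $B(t)$. An oscillating perturbation of the metric replaces $B$ by a family of matrices with average $B$. On a surface, negative curvature means that $B^{-1/2}$ is strictly convex, and any positive function is approximately an average of narrow peaks with this property. In higher dimensions the peaks have rank one and point in many directions, and a sum of negatively curved terms is usually not negatively curved. We shall combine the peaks along any geodesic segment whose ends are long stretches of almost constant curvature. We then create such stretches on every geodesic, and separate the remaining segments into disjoint flow boxes.

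\begin{remark}
Several tools are adapted from elsewhere. The decomposition into rank one terms is that of Nash \cite{Na}, and the oscillations are a form of Gromov's convex integration \cite{Gr}. Lemma \ref{walls} is a variant of the holonomic approximation of Eliashberg and Mishachev \cite{EM}, and Lemma \ref{marker} is a version for flows of the topological towers of \cite{BC}. A Riemannian precedent for the flexibility of an upper curvature bound is Lohkamp's work on Ricci curvature \cite{Lo}.
\end{remark}

\begin{remark}
The metrics we construct are in general not Riemannian, even if $F$ is. We do not claim that their geodesic flows are conjugate to that of $F$, and we obtain no pinching estimate.
\end{remark}

The preliminaries are in \S\ref{prelim}. In \S\ref{deform} we realize deformations of Jacobi curves by perturbations of the metric. Segments with almost constant curvature at their ends are treated in \S\ref{segments}, and such ends are produced in \S\ref{intervals}. The proof is completed in \S\ref{proof}.

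\section{Preliminaries}\label{prelim}

Let $\dim M=m+1$. We identify the unit co-sphere bundles of all metrics with the bundle $\Sigma$ of rays in $T^*M$. The contact and vertical distributions are then independent of the metric. We fix $\alpha\in(0,1)$. The phrase \emph{there are small perturbations} with some property means that there are smooth Finsler metrics with that property arbitrarily $C^{1,\alpha}$-close to the given one.

\subsection{Positive curves and their curvature}

A curve $\ell(t)$ of Lagrangian subspaces of $\R^{2m}$ is \emph{positive} if its Wronskian is positive definite. An orthonormal normal frame and its derivative then give symplectic maps $\Phi(t)$ such that $\ell(t)=\Phi(t)^{-1}\{x=0\}$ and the curves $(x,p)=\Phi(t)v$ solve
\begin{equation}\label{jacobi}
x'=p,\qquad p'=-R(t)x .
\end{equation}
The symmetric matrix $R$ represents the Jacobi endomorphism, and we call it the \emph{curvature} of $\ell$. It is defined up to a constant orthogonal conjugation and depends continuously on $\ell$ in the $C^3$ topology. Closeness of curves always refers to this topology. The Jacobi curves of a Finsler metric are positive, and their quotients $\langle Rx,x\rangle/|x|^2$ are the flag curvatures \cite[\S3.2]{DV}. We say that $\ell$ is \emph{negatively curved} if $R<0$.

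Let $P$ be a Lagrangian subspace transverse to every $\ell(t)$, and take linear symplectic coordinates $(q,\theta)$ with $P=\{\theta=0\}$. In this \emph{chart},
\[
\ell(t)=\{q=-S(t)\theta\},\qquad B:=S'>0 .
\]
The solutions of \eqref{jacobi} are $x=Y(q+S\theta)$, where $Y$ is the invertible matrix solution corresponding to $P$, and $B=(Y^TY)^{-1}$. The slope $U=Y'Y^{-1}$ is symmetric and satisfies $U'+U^2+R=0$.

For any curve $B$ of symmetric forms, put
\[
\Q_B(y,\zeta)=B''(y,y)+6B'(y,\zeta)+6B(\zeta,\zeta).
\]
This expression is linear in $B$.

\begin{lemma}\label{test}
A positive curve is negatively curved at time $t$ if and only if for every $y\neq0$ there is $\zeta$ with $\Q_B(y,\zeta)<0$ at that time.
\end{lemma}

\begin{proof}
We have $B'=-2Y^{-1}UY^{-T}$ and $B''=Y^{-1}(6U^2+2R)Y^{-T}$. With $x=Y^{-T}y$, this gives $\Q_B(y,\zeta)=2\langle Rx,x\rangle+6|Y^{-T}\zeta-Ux|^2$.
\end{proof}

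If $f$ is a positive function, $\mu=f'/f$, and $A$ is a curve of symmetric forms, then
\begin{equation}\label{scalar}
f^2\,\Q_{f^{-2}A}(y,\mu y)=\bigl(-2(f''/f)A+2\mu A'+A''\bigr)(y,y).
\end{equation}
We also note that, for $\phi=(\sum a_i^2)^{1/2}>0$,
\begin{equation}\label{norm}
\phi'^2\le\sum a_i'^2,\qquad\text{and}\qquad \phi''\ge k\phi\ \text{ if }\ a_ia_i''\ge ka_i^2\ \text{ for all } i .
\end{equation}
The first assertion is Cauchy--Schwarz, and the second follows from it by differentiating $\phi^2$ twice.

\subsection{Twist and hyperbolicity}

By \eqref{jacobi}, the Wronskian of the pull-back of a Lagrangian graph $p=U(t)x$ is $U'+U^2+R$. The index form $\Ind(x)=\int(|x'|^2-\langle Rx,x\rangle)\,dt$ satisfies
\begin{equation}\label{index}
\Ind(x)=\int\bigl(|x'-Ux|^2-\langle(U'+U^2+R)x,x\rangle\bigr)dt+\bigl[\langle Ux,x\rangle\bigr].
\end{equation}

Let $E^u,E^s$ be invariant Lagrangian subspaces along an orbit, which are graphs with slopes $U^u,U^s$. We call $U^u-U^s$ their \emph{gap}. If they are transverse, then in a chart with $E^s=\{\theta=0\}$ and $E^u=\{q=0\}$ the gap is $Y^{-T}S^{-1}Y^{-1}$. Hence, for $c>0$,
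\begin{equation}\label{gap}
c\le U^u-U^s\le C\quad\Longleftrightarrow\quad S>0\ \text{ and }\ cS\le S'\le CS .
\end{equation}
Applying \eqref{index} with $U^u$ before a given time and with $U^s$ after it, we see that a gap of at least $c$ implies
\begin{equation}\label{sobolev}
\Ind(x)\ge c\,\sup|x|^2\quad\text{for all $x$ vanishing at the ends of an interval.}
\end{equation}

The next proposition is essentially classical; compare \cite{Eb,Ma,CI}. We include a proof because we need its constants.

\begin{proposition}\label{twist}
The flow $\varphi_t$ is Anosov if and only if some Legendrian distribution has negative twist. Such a distribution is a graph $p=Ux$. If $U'+U^2+R\le-\kappa^2<0$, then the unstable and stable bundles are graphs whose gap lies between positive constants depending only on $\kappa$ and on bounds for $|U|$ and $|R|$.
\end{proposition}

\begin{proof}
Let $\mathcal L$ have negative twist. To see that it is a graph we use Ma\~n\'e's argument \cite{Ma}. The vertical distribution has positive twist, so along an orbit it meets $\mathcal L$ in isolated crossings, all of the same sign. Their number in $[0,t]$, with multiplicities, differs by a bounded amount from the integral along the orbit of a closed $1$-form $\sigma$ representing the Maslov class. If $X$ generates the flow, then $\sigma(X)$ has mean zero for the Liouville volume, since the contraction of that volume with $X$ is exact. A crossing would persist on nearby orbits and make the mean number of crossings grow linearly in $t$. So there are none.

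Now \eqref{index} bounds $\Ind(x)$ below by a multiple of $\int(|x'|^2+|x|^2)$, which gives \eqref{sobolev} with $c$ depending only on the stated bounds. Thus there are no conjugate points. The Green solutions $U^u,U^s$ of the Riccati equation exist, as the limits of the slopes of the solutions vanishing at times $-T$ and $T$, and they are bounded by $\sup|R|^{1/2}$. Testing \eqref{sobolev} on Jacobi fields with one corner that vanish at $\pm T$ gives $U^u-U^s\ge c$. By \eqref{gap}, $|Yv|^2=B^{-1}(v,v)$ decays at a uniform exponential rate on $E^s$. The same holds on $E^u$ in negative time, so the flow is Anosov.

Conversely, let the flow be Anosov. Take a continuous inner product $b$ on $E^u$ whose derivative along the flow is continuous and positive definite, and define $N:E^u\to E^s$ by $\omega(u,Nu')=-b(u,u')$. The graph of $N$ is Lagrangian, and its Wronskian is $-b'$. Approximating it by a smooth Legendrian distribution, together with its derivative along the flow, preserves the negative twist.
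\end{proof}

\subsection{Rank one decompositions}

\begin{lemma}\label{rankone}
\begin{enumerate}
\item On any compact set of positive definite matrices one can write $E=\sum_jc_j(E)u_ju_j^T$, with finitely many $u_j\in\Z^m\setminus0$ and smooth functions $c_j\ge0$.
\item Let $u_1,\dots,u_n\in\Z^m\setminus0$, with repetitions allowed. There are smooth $1$-periodic functions $\beta_j\ge0$ of mean one, and $\hat\beta_j$ with values in $[0,1]$ and equal to $1$ on $\supp\beta_j$, such that for every $\vartheta\in\R^m$ the family of those $u_j$ with $\hat\beta_j(\langle u_j,\vartheta\rangle)\neq0$ is linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Each positive definite matrix is interior to a cone spanned by finitely many $uu^T$ with $u\in\Z^m$. This gives (1) locally, and a partition of unity gives it globally. For (2), take $1,\sigma_1,\dots,\sigma_n$ rationally independent. A dependent family of the $u_j$ satisfies an integer relation, so the corresponding equations $\langle u_j,\vartheta\rangle=\sigma_j \pmod 1$ have no common solution. By compactness of the torus, it suffices to support $\hat\beta_j$ close enough to $\sigma_j+\Z$.
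\end{proof}

\section{Deformations of Jacobi curves in a flow box}\label{deform}

\subsection{Realization by Finsler metrics}

A \emph{flow box} $D\times J$ consists of a bounded open set $D\subset\R^{2m}$, a compact interval $J$, and symplectic coordinates $(z,t,r)$ on an open subset of $T^*M\setminus0$, with $r=F^*-1$, whose range contains $D\times J\times\{0\}$. The flow is translation in $t$, and the orbit over $z$ has a Jacobi curve $\ell(z,\cdot)$ in $\R^{2m}$. Every injective orbit segment lies in a flow box. The hypersurface $t=\min J$, with the functions $z$ on it, determines a nearby flow box for every $C^1$-close metric, over any relatively compact part of $D$.

Let $h(z,t)$ be $C^1$-small, with Hamiltonian flow $\psi_t$ starting at $t=\min J$. The hypersurface $r=-h$ is star-shaped, and its characteristics are the curves $(\psi_t(z),t)$. Its vertical space, and the value of the canonical $1$-form on its characteristic direction, depend only on its tangent space. Its Jacobi curves and its length element are therefore
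\begin{equation}\label{newcurve}
D\psi_t(z)^{-1}\,\tilde\ell\bigl(\psi_t(z),t,j^1h\bigr)\qquad\text{and}\qquad \tilde a\bigl(\psi_t(z),t,j^1h\bigr)\,dt .
\end{equation}
Here the $1$-jet $j^1h$ is taken at $(\psi_t(z),t)$, and $\tilde\ell,\tilde a$ are fixed smooth maps that reduce to $\ell$ and $1$ on the zero jet. The same formula applies to the pull-backs of any smooth Legendrian distribution.

\begin{lemma}\label{realize}
Let $h_\nu$ be supported in a fixed compact subset of $D\times\operatorname{int}J$, with flows $\psi^\nu_t$. Suppose that $\psi_t^\nu-{\rm id}$ tends uniformly to zero and that $D\psi_t^\nu$ is bounded, in both cases together with each $t$-derivative. Suppose also that the curves $D\psi^\nu_t(z)^{-1}\ell(z,t)$ are uniformly positive. Then, for large $\nu$, $r=-h_\nu$ defines a Finsler metric $F_\nu$ whose Jacobi curves are arbitrarily close to these curves, and $F_\nu\to F$ in $C^{1,\alpha}$.
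\end{lemma}

\begin{proof}
Omit $\nu$ and put $H(z,t)=h(\psi_t(z),t)$. Since $d_zH=\omega(\partial_t\psi_t,D\psi_t\,\cdot)$, the function $H$ tends to zero with each $t$-derivative. Along the trajectories,
\[
h=H,\qquad \partial_th=\partial_tH,\qquad d_zh=\omega(\partial_t\psi_t,\cdot).
\]
So $j^1h$ tends to zero along them with each $t$-derivative, and \eqref{newcurve} gives the claim on the Jacobi curves. The Wronskian is the fibrewise Hessian of $F_\nu^*$, so the new co-spheres are uniformly strongly convex. Differentiating the displayed identities shows that $h$ is bounded in $C^2$. Hence $F_\nu$ is bounded in $C^2$ and tends uniformly to $F$, and we conclude by interpolation.
\end{proof}

After such a perturbation we pass to the new flow box with the same bottom face and the same labels $z$. Its top face is displaced by an arbitrarily small amount. This is harmless, since our perturbations stay a fixed distance from the ends of $J$ and our conclusions are open conditions.

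\subsection{Oscillations}

Let $z=(q,\theta)$ be linear symplectic coordinates. Let $W(z,t,\vartheta)$ be smooth, $\Z^m$-periodic in $\vartheta$ and compactly supported in $z$. Assume that it vanishes for $t$ near $\min J$ and is independent of $t$ near $\max J$.

\begin{lemma}\label{oscillate}
Let $\psi^\nu_t$ be the time-one map of the Hamiltonian $z\mapsto\nu^{-2}W(z,t,\nu\theta)$. Then, together with each $t$-derivative,
\[
\psi^\nu_t={\rm id}+O(1/\nu),\qquad
D\psi^\nu_t(z)=\begin{pmatrix}\Id&W_{\vartheta\vartheta}(z,t,\nu\theta)\\0&\Id\end{pmatrix}+O(1/\nu).
\]
\end{lemma}

\begin{proof}
With $\vartheta=\nu\theta$ as an extra variable, Hamilton's equations are
$\dot q=\nu^{-1}W_\vartheta+\nu^{-2}W_\theta$, $\dot\theta=-\nu^{-2}W_q$, $\dot\vartheta=-\nu^{-1}W_q$.
This system depends smoothly on $1/\nu$. Therefore
$\psi^\nu_t(z)=z+\nu^{-1}(W_\vartheta,0)+\nu^{-2}\Psi_\nu$, evaluated at $(z,t,\nu\theta)$, with $\Psi_\nu$ bounded in $C^\infty$. Now differentiate.
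\end{proof}

The isotopy $\psi_t^\nu$ is generated by a Hamiltonian with compact support in $D\times\operatorname{int}J$. In a chart, its effect is to add $W_{\vartheta\vartheta}$ to $S$. In particular, let $u_j\in\Z^m$, and let $b_j(z,t,\sigma)$ be compactly supported in $D\times\operatorname{int}J$ and $1$-periodic with mean zero in $\sigma$. Integrating once in $t$ and twice in $\sigma$, we obtain small perturbations that effect
\begin{equation}\label{add}
B\longmapsto B+\sum_jb_j\bigl(z,t,\nu\langle u_j,\theta\rangle\bigr)\,u_ju_j^T
\end{equation}
up to an arbitrarily small error, provided the result is positive definite for all values of $\nu\theta$.

\subsection{Walls}

Let $g_s(z,t)\in{\rm Sp}(2m)$, $0\le s\le1$, be a smooth family with $g_0=\Id$. Assume that it equals $\Id$ for $t$ near $\min J$, that it is independent of $t$ near $\max J$, and that the curves
\[
\ell_s(z,t)=g_s(z,t)^{-1}\ell(z,t)
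\]
are positive. No condition on averages is imposed. We show that $\ell_1$ can nevertheless be realized along a wiggled grid. Let $\Gamma_\delta\subset\R^{2m}$ be the set of points with some coordinate in $\delta\Z$.

\begin{lemma}\label{walls}
Let $K\subset D$ be compact and $\delta>0$. There are small perturbations, supported in the box, each with a smooth compactly supported $s:D\to[0,1]$ and a smooth $\pi:D\to\R^{2m}$, such that
\begin{enumerate}
\item the new Jacobi curve over $z$ is $\delta$-close to $\ell_{s(z)}(z,\cdot)$;
\item $|\pi-{\rm id}|<\delta$, and $s=1$ near $K\cap\pi^{-1}(\Gamma_\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over a compact neighborhood of $K$. Products of transvections along suitable fixed vectors give coordinates on ${\rm Sp}(2m)$ near $\Id$. Subdividing $[0,1]$ finely, we can thus write $g_1=T_1\cdots T_n$, with $T_1\cdots T_k$ close to $g_{k/n}$. Each $T_k$ is a transvection along a fixed vector, with a coefficient $b_k(z,t)$ that is $C^3$-small in $t$, zero near $\min J$ and independent of $t$ near $\max J$.

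We construct isotopies $\psi^k$, maps $\pi_k$ and functions $s_k$, starting from ${\rm id}$, ${\rm id}$ and $0$, so that $D\psi^k$ is close to $g_{s_k}$ everywhere. We also require that, on a set
\[
O_k=\{z\in D_k:\operatorname{dist}(\pi_k(z),\Gamma_\delta)<r_k\},\qquad D_k\supset K\text{ open},\quad r_k>0,
\]
we have $s_k=k/n$ and $D\psi^k$ is as close as we wish to $T_1\cdots T_k$.

Suppose stage $k-1$ is done. Let $e$ be a small nonzero multiple of $(1,\dots,1)$, with $|e|<\min(r_{k-1}/2,\delta/n)$. Take a smooth $\gamma:\R^{2m}\to[0,1]$ that equals $1$ near $\Gamma_\delta$ and is supported within $r_{k-1}/2$ of it. Each loop $w-e\sin2\pi\sigma$ meets $\Gamma_\delta$ finitely often. So, if the support is thin enough, the mean $\bar\gamma(w)$ of $\gamma$ along this loop is at most $1/2$ for all $w$. The function
\[
\xi(w,\sigma)=\frac{\gamma(w-e\sin2\pi\sigma)-\bar\gamma(w)}{1-\bar\gamma(w)}\in[-1,1]
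\]
has mean zero, and vanishes when $\operatorname{dist}(w,\Gamma_\delta)\ge r_{k-1}$.

Let $\chi$ be a cut-off function supported in $D_{k-1}$ and equal to $1$ near $K$. Choose coordinates in which $T_k$ is $q_1\mapsto q_1+b_k\theta_1$. Lemma \ref{oscillate} gives an isotopy $\psi$ whose derivative is close to the transvection with coefficient $\chi(z)\,\xi(\pi_{k-1}(z),\nu\theta_1)\,b_k(z,t)$. Put
\[
\psi^k_t=\psi_t^{k-1}\circ\psi_t,\qquad \pi_k=\pi_{k-1}-e\sin2\pi\nu\theta_1,\qquad s_k=s_{k-1}+\chi\,\gamma(\pi_k)/n .
\]
The coefficient vanishes outside $O_{k-1}$, and it equals $b_k$ where $\chi=\gamma(\pi_k)=1$. For large $\nu$ this completes stage $k$.

The bounds on $D\psi^n$ and its $t$-derivatives do not depend on the frequencies, if these are chosen successively large. So Lemma \ref{realize} applies.
\end{proof}

\begin{definition}\label{removable}
A smooth path $(\ell_s)_{0\le s\le1}$ of positive curves on $J$ is \emph{removable} if $\ell_1$ is negatively curved and there are $\delta>0$ and a compact $J_0\subset\operatorname{int}J$ with the following property. Let $D\times J$ be a flow box of any Finsler metric, and let $s:D\to[0,1]$ be smooth, with $1-s$ compactly supported. If each $\ell(z,\cdot)$ is $\delta$-close to $\ell_{s(z)}$, then there are small perturbations, compactly supported in $D\times J_0$, that are negatively curved on $D\times J$.
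\end{definition}

Removability is invariant under linear symplectic maps. It is also an open condition, since nearby paths are removable with constant $\delta/2$. In particular, $\delta$ and $J_0$ can be chosen uniformly on a compact family of removable paths.

\begin{lemma}\label{fragment}
In Lemma \ref{walls}, suppose that the path $\ell_s(z,\cdot)$ is removable for every $z\in K$. Then there are small perturbations, supported in the box, each with an open set $K\subset\Omega\Subset D$ and a function $s:D\to[0,1]$, such that
\begin{enumerate}
\item the new metric is negatively curved on $\overline\Omega\times J$;
\item over $z\notin\Omega$ the new curve is $\delta$-close to $\ell_{s(z)}(z,\cdot)$, and $s=1$ on $\partial\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{walls} to a compact neighborhood of $K$, with $\delta$ very small. Consider the open cubes $C$ of the grid whose closures meet $\pi(K)$. The sets $\pi^{-1}(C)$ are disjoint. Each lies within $O(\delta)$ of a point $z_0\in K$, and $s=1$ near its boundary. Definition \ref{removable} for the path at $z_0$ therefore applies to $\pi^{-1}(C)\times J$. Perform these perturbations, and let $\Omega$ be the preimage under $\pi$ of the interior of $\bigcup\overline C$. At the points of $\overline\Omega$ outside the sets $\pi^{-1}(C)$ we have $s=1$, so the curvature is negative there too.
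\end{proof}

\section{Segments with isotropic ends}\label{segments}

\subsection{Statement of the result}

Fix $\lambda_0\ge1$. An interval of time is \emph{$\varepsilon$-isotropic} if $|R+\lambda^2\Id|<\varepsilon$ on it, for some constant $\lambda\in[1,\lambda_0]$.

\begin{proposition}\label{cell}
There are $\varepsilon\in(0,1)$ and $L>0$, depending only on $m$ and $\lambda_0$, with the following property. Let $R$ be a smooth curve of symmetric matrices on an interval $J$ of length at least $2L$. Suppose that the first and last subintervals of length $L$ are $\varepsilon$-isotropic, and that \eqref{sobolev} holds on $J$ with $c=1$. Then every smooth path of positive curves with curvatures $(1-s)R-s\Id$ is removable.
\end{proposition}

It will be essential that no bound is required on the length of $J$, or on $R$ away from its ends.

\subsection{A linear path}

Fix a smooth nonincreasing function $\rho$ and a number $a>0$ with
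\[
\rho=1\text{ on }(-\infty,0],\qquad\rho=0\text{ on }[a,\infty),\qquad|\rho'|\le1,\qquad\rho''\ge-\rho/2 .
\]
To obtain them, stretch a cut-off function that is convex where it is at most $1/2$. Let $d(t)$ be the distance from $t$ to the ends of $J$, and put $d_0=(m+3)a$.

\begin{lemma}\label{linear}
There is $\eta=\eta(m,\lambda_0)>0$ with the following property. On an interval $J$ longer than $2d_0$, let $B_1=f^{-2}A$ and $E=\chi E_0$ be smooth, and suppose that
\begin{enumerate}
\item $f>0$, $f''>0$, $A>0$, and $\Q_{B_1}(y,\mu y)<0$ for $y\ne0$, where $\mu=f'/f$;
\item where $d\le d_0$, the function $f$ decreases as $d$ increases, and
\[
f\le f''\le\lambda_0^2f,\qquad|f'|\le\lambda_0f,\qquad-\eta A\le A',A''\le\eta A;
\]
\item $\chi\ge0$ is supported in $\{d>d_0\}$, and $E_0>0$ on $\supp\chi$.
\end{enumerate}
Then a path given in a fixed chart by $B=B_1+(1-s)E$ is removable.
\end{lemma}

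\begin{proof}
By Lemma \ref{rankone}, $E=\sum_jc_j(t)u_ju_j^T$, with $c_j\ge0$ supported in $\supp\chi$ and not identically zero. We describe a family of negatively curved curves, and then reach it by oscillations.

\medskip
{\bf I.} \emph{The family.} Let $I$ be a set of indices such that $(u_j)_{j\in I}$ is linearly independent. Take real numbers $n_j\in[0,m-1]$, with $n_j\ge n_i+1$ for $i<j$ in $I$, and $p_j\in[0,\Lambda]$. The constant $\Lambda$ will be fixed in step III. Put
\[
A_j=A+\sum_{i\in I,\,i<j}p_iu_iu_i^T,\qquad\rho_j=\rho\bigl(d-(n_j+1)a\bigr),\qquad
w_j=\frac{p_j(1-\rho_j^2)}{f^2(1+p_jv_j\rho_j^2)} .
\]
On each half of $J$, the constant $v_j$ is the value of $A_j^{-1}(u_j,u_j)$ at $d=(n_j+1)a$. Thus $w_j$ passes from $0$ to $p_jf^{-2}$ in the \emph{zone} $(n_j+1)a\le d\le(n_j+2)a$. These zones have disjoint interiors and lie in $\{d\le(m+1)a\}$.

When $p_j=\Lambda$, we also allow $w_j$ to be replaced by $\Lambda\phi^{-2}$ on $\{d\ge(m+1)a\}$, where
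\[
\phi^2=(1-\tau)f^2+\tau\Bigl(f^2\rho_*^2+r^2\chi_*^2\bigl(\sinh^2(t-t_0)+e\bigr)\Bigr).
\]
Here $\rho_*=\rho(d-(m+2)a)$ and $\chi_*=1-\rho(d-(m+1)a)$. The parameters are $\tau\in[0,1]$, $t_0\in J$ and $e\in(0,1]$. We claim that, for a small fixed $r>0$,
\begin{equation}\label{phi}
\phi''\ge k_0\phi,\qquad\phi+|\phi'|\le C,
\end{equation}
with positive constants independent of the parameters. Where $\chi_*<1$ we have $\rho_*=1$, so $\phi$ is $C^2$-close to $f$. Where $\chi_*=1$ we apply \eqref{norm}, using $\sinh^2+e=(1-e)\sinh^2+e\cosh^2$ and
\begin{equation}\label{frho}
(f\rho_*)''=f''\rho_*+2f'\rho_*'+f\rho_*''\ge f\rho_*/2 .
\end{equation}
This inequality follows from (2), and it holds for $\rho_j$ as well.

Steps II and III show that, for large $\Lambda$, there is $\delta_0>0$ such that all the curves
\begin{equation}\label{family}
B=B_1+\sum_{j\in I}w_ju_ju_j^T+\mathcal E,\qquad\|\mathcal E\|_{C^2}<\delta_0,
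\end{equation}
are positive and negatively curved.

\medskip
{\bf II.} \emph{The region $d\le(m+1)a$.} Only the parameters $n_j,p_j$ enter here, and they range over a compact set. So we may take $\mathcal E=0$. Outside the zones, $f^2B$ is locally $A$ plus a constant semidefinite matrix, and \eqref{scalar} gives the claim for small $\eta$.

On a component of the zone of $j$ we have $B=f^{-2}A_j+w_ju_ju_j^T$. Choose coordinates in which $A_j=\Id$ at $d=(n_j+1)a$ and $u_j$ is parallel to the first basis vector $e_1$. Then $\|A_j-\Id\|_{C^2}\le C\eta$ on this component, and
\[
B=\Delta+f^{-2}(A_j-\Id),\qquad
\Delta=f^{-2}\operatorname{diag}(\tilde\rho^{-2},1,\dots,1),\qquad
\tilde\rho^2=\frac{1+p_jv_j\rho_j^2}{1+p_jv_j}.
\]
By \eqref{norm} and \eqref{frho}, $|\tilde\rho'|\le1$ and $(f\tilde\rho)''\ge f\tilde\rho/2$. Put $\zeta=\mu y+(\tilde\rho'/\tilde\rho)y_1e_1$. Applying \eqref{scalar} to each diagonal entry gives $\Q_\Delta(y,\zeta)\le-\Delta(y,y)$. Moreover $f^{-2}(|y|^2+|\zeta|^2)\le C\Delta(y,y)$. Hence
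\[
\Q_B(y,\zeta)\le-(1-C\eta)\Delta(y,y).
\]
The constants in this step depend only on $m$ and $\lambda_0$. We fix $\eta$ accordingly and apply Lemma \ref{test}.

\medskip
{\bf III.} \emph{The region $d\ge(m+1)a$.} Let $I'\subset I$ be the set of indices with $w_j=\Lambda\phi_j^{-2}$; for the others $w_j=p_jf^{-2}$. Fix vectors $u_j^*$ with $\langle u_i,u_j^*\rangle=\delta_{ij}$ for $i,j\in I$, and put
\[
\zeta=\mu y+\sum_{j\in I'}\Bigl(\frac{\phi_j'}{\phi_j}-\mu\Bigr)\langle u_j,y\rangle u_j^*,\qquad
N=\sum_{j\in I'}w_j\langle u_j,y\rangle^2 .
\]
By \eqref{scalar} and \eqref{phi}, the terms $w_ju_ju_j^T$, $j\in I$, contribute at most $-2k_0N$ to $\Q_B(y,\zeta)$. Also $|\zeta-\mu y|^2\le CN/\Lambda$, by \eqref{phi}. For small $\delta_0$, hypothesis (1) and Young's inequality give
\[
\Q_{B_1+\mathcal E}(y,\zeta)\le-k_1|y|^2+C|\zeta-\mu y|^2,\qquad k_1>0 .
\]
There are finitely many sets $I$, so none of these constants depends on $\Lambda$ or on the parameters. For large $\Lambda$ we get $\Q_B(y,\zeta)\le-k_1|y|^2$.

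\medskip
{\bf IV.} \emph{Separation of directions.} Consider a flow box as in Definition \ref{removable}, with $\delta$ so small that the initial error in $B$ is less than $\delta_0/2$. Apply \eqref{add} with $b_j=(1-s)(\beta_j-1)c_j$, where $\beta_j$ is given by Lemma \ref{rankone}. Up to the initial error and an arbitrarily small one, the curves become
\[
B_1+\sum_jh_j(z)c_j(t)u_ju_j^T,\qquad h_j=(1-s)\,\beta_j(\nu\langle u_j,\theta\rangle).
\]
Put $I(z)=\{j:h_j(z)>0\}$ and $n_j(z)=\sum_{i<j}\hat\beta_i(\nu\langle u_i,\theta\rangle)$. By Lemma \ref{rankone}(2), these satisfy the requirements of step I at every $z$.

\medskip
{\bf V.} \emph{Concentration in time.} For each $j$, in increasing order, we replace $h_jc_j$ by a function $w_j$ whose parameters depend smoothly on $z$, with $p_j=0$ where $h_j$ is very small. By \eqref{add}, it suffices to find a smooth family of loops of such functions with mean $C^2$-close to $h_j(z)c_j$. We then take $b_j$ to be the loop minus its mean.

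Let $w^{t_0}$ be the function $w_j$ with $p_j=\Lambda$ and $\tau=1$. On $\{d\ge d_0\}$ it equals $\Lambda r^{-2}(\sinh^2(t-t_0)+e)^{-1}$. Let $M_e$ be the integral of this expression over $\R$, so that $M_e\to\infty$ as $e\to0$. Then, uniformly in $z$,
\[
M_e^{-1}\int c_j(t_0)\,w^{t_0}\,dt_0\longrightarrow c_j\quad\text{in }C^2(J).
\]
Indeed, on $\{d\ge d_0\}$ this is convolution with an approximate identity. On $\{d\le d_0\}$ the functions $w^{t_0}$, $t_0\in\supp\chi$, are bounded in $C^2$ independently of $e$.

Fix a small $e$ and put $\sigma_0=M_e^{-1}\int c_j$, so that $\sigma_0h_j<1$. Consider the path of parameters that raises $p_j$ from $0$ to $\Lambda$, then raises $\tau$ from $0$ to $1$, and then moves $t_0$ across $\supp\chi$. Traverse it forth and back, pausing at its ends and corners, with a distribution of time close to the probability measure proportional to $c_j(t_0)\,dt_0$. This gives a smooth loop with mean as close as we wish to $M_e^{-1}\sigma_0^{-1}\int c_j(t_0)w^{t_0}dt_0$.

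At the point $z$, run this loop during $0\le\sigma\le\sigma_0h_j(z)$, and rest at $p_j=0$ for the remaining time. The mean is close to $h_jc_j$. Below a small threshold for $h_j$, both $h_jc_j$ and the contribution of any portion of the path are negligible. There we traverse only an initial portion, which shrinks to the starting point when $h_j$ is below half the threshold. The resulting family is smooth in $z$ and compactly supported.

When all indices have been treated, every Jacobi curve in the box has the form \eqref{family}.
\end{proof}

\subsection{Proof of Proposition \ref{cell}}

Write $J=[t_-,t_+]$, and let $(\ell_s)$ be the given path. The curvature $-\Id$ satisfies \eqref{sobolev} with $c=2$. So each $R_s=(1-s)R-s\Id$ satisfies the hypotheses, with constants $\lambda_\pm(s)$ at the two ends that are smooth in $s$ and equal to $1$ at $s=1$. We usually omit $s$.

\medskip
{\bf I.} \emph{A chart that matches the ends.} By \eqref{sobolev} there are no conjugate points in $J$. Let $Y_\pm$ be the matrix solutions with $Y_\pm(t_\pm)=\Id$ and $Y_\pm(t_\mp)=0$. The matrix $N=Y_+'(t_-)$ is invertible. Let $O$ be the orthogonal matrix for which $NO$ is symmetric and positive definite, and put $Y=Y_-+Y_+O$. This solution depends smoothly on $s$, and it is Lagrangian because $Y'(t_-)$ is symmetric. For $t<t_+$,
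\[
Y=Y_-\Bigl(\Id+\Bigl(\int_{t_-}^t(Y_-^TY_-)^{-1}\Bigr)NO\Bigr).
\]
A product of two positive semidefinite matrices has nonnegative eigenvalues, and $Y(t_+)=O$. So $Y$ is invertible on $J$ and defines a chart, with $B=(Y^TY)^{-1}$.

For a unit vector $v$, let $x_0$ be $e^{-\lambda_-(t-t_-)}v$, cut off on $[t_-+L-1,t_-+L]$. Then $x=Y_-v-x_0$ vanishes at both ends, and
\[
\sup|x|^2\le\Ind(x)=\int\langle x_0''+R_sx_0,x\rangle\le C(\varepsilon+e^{-L})\sup|x| .
\]
The same argument applies to $Y_+$. Thus, on all of $J$,
\begin{equation}\label{Y}
\bigl|Y-e^{-\lambda_-(t-t_-)}\Id-e^{-\lambda_+(t_+-t)}O\bigr|\le\delta_1:=C(\varepsilon+e^{-L}),
\end{equation}
where $C$ depends only on $\lambda_0$.

\medskip
{\bf II.} \emph{A negatively curved curve below $B$.} Let $f_0=e^{-\lambda_-(t-t_-)}+e^{-\lambda_+(t_+-t)}$. Take fixed cut-off functions $\chi$ and $\chi_1$ of $d$, rising from $0$ to $1$ on $[d_0+1,d_0+2]$ and $[d_0+2,d_0+3]$ respectively. Choose $\eta_1>0$ much smaller than $\eta$. Then choose $\varepsilon$ small and $L$ large in terms of $\eta_1$, $d_0$ and $\lambda_0$.

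At $s=1$, $Y$ is the scalar matrix $f_0/f_0(t_-)$. Hence $|Y|<(1+\eta_1)f_0$ for $s$ near $1$. Let $\kappa(s)\in[0,1]$ be smooth, with $\kappa(1)=0$, and equal to $1$ outside this range of $s$. Put
\[
f=(1+\eta_1)f_0+\delta_1\kappa(s)\chi_1,\qquad
E=\chi\,(B-f^{-2}\Id),\qquad B_1=B-E .
\]

We check the hypotheses of Lemma \ref{linear}. On $\{d\le d_0+3\}$ we have $f_0\ge e^{-\lambda_0(d_0+3)}$, and $\delta_1$ is much smaller than $\eta_1f_0$. It follows that $f''>0$ and, by \eqref{Y}, that $f>|Y|$ on all of $J$. So $B>f^{-2}\Id$, which gives (3).

On $\{d\le d_0+2\}$, the equation $Y''=-R_sY$ upgrades \eqref{Y} to a $C^2$ estimate. There $f^2B$, and hence $A=f^2B_1$, is within $O(\eta_1)$ of $\Id$ in $C^2$. This gives (2) and, by \eqref{scalar}, gives (1) on that set. Elsewhere $A=\Id$, and (1) follows from $f''>0$.

Consequently, for each $s$, the path $r\mapsto\ell_{s,r}$ starting at $\ell_s$ with velocities $B-rE$ is removable. It has the form $g_{s,r}^{-1}\ell_s$, where $g_{s,r}(t)$ is the shear of the chart by $-r\int_{t_-}^tE$. At $s=1$ the matrix $f^2B$ is constant, so $f^2(B-rE)$ is within $O(\eta_1)$ of $\Id$ in $C^2(J)$, and $f''=f$. Thus all the curves $\ell_{1,r}$ are negatively curved.

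\medskip
{\bf III.} \emph{Conclusion.} Consider a flow box and a function $s(z)$ as in Definition \ref{removable}. For small $\delta$, the paths $r\mapsto g_{s(z),r}^{-1}\ell(z,\cdot)$ are removable, by openness and compactness. Apply Lemma \ref{fragment} to them, with $K=\supp(1-s)$. The curvature becomes negative over $\overline\Omega$. Over any other point $s(z)=1$, so the new curve is close to some $\ell_{1,r}$ and is negatively curved as well. \qed

\section{Isotropic intervals on every geodesic}\label{intervals}

\begin{proposition}\label{rooms}
Let $F$ be as in Theorem \ref{main}. After multiplying $F$ by a constant, there is $\lambda_0\ge1$ such that, for all $\varepsilon,L>0$, there are small perturbations of $F$ with the following properties:
\begin{enumerate}
\item \eqref{sobolev} holds along every orbit with $c=3/2$;
\item every orbit has an $\varepsilon$-isotropic interval of length $L$.
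\end{enumerate}
\end{proposition}

The intervals will be created in long flow boxes. Short closed orbits lie in no such box, so we treat them first.

\subsection{Short closed orbits}

\begin{lemma}\label{closed}
There are $\kappa,c,C>0$ such that, for every $T_0$, there are small Anosov perturbations of $F$ with gap between $c$ and $C$, and with $R=-\kappa^2\Id$ on all their closed orbits of period at most $T_0$.
\end{lemma}

\begin{proof}
Let $U$ and $\kappa$ be as in Proposition \ref{twist}. For $s\in[0,1]$ put $R_s=(1-s)R-s\kappa^2\Id$ and $U_s=(1-s)U$. Then
\begin{equation}\label{Us}
U_s'+U_s^2+R_s=(1-s)(U'+U^2+R)-s(1-s)U^2-s\kappa^2\le-\kappa^2 .
\end{equation}
As $F$ is Anosov, the union $\Pi$ of its closed orbits of period at most $T_0$ consists of finitely many circles. Let $G$ be a smooth function on $\Sigma$ that vanishes with its differential along $\Pi$ and has quadratic part $-\frac12\langle(R+\kappa^2)x,x\rangle$ there. Let $\varrho$ be the distance to $\Pi$ in an auxiliary Riemannian metric. Take a cut-off function $\chi$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$, and put
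\[
s_\nu=\chi(\nu^{-1}\log\varrho),\qquad F_\nu^*=F^*(1+s_\nu G).
\]
The functions $s_\nu G$ are bounded in $C^2$ and tend to zero in $C^1$. The circles in $\Pi$ remain orbits, and their curvature becomes $-\kappa^2\Id$. Let $\mathcal L_\nu$ be the graph of $(1-s_\nu)U$ in the coordinates $(x,p)$ of $F$.

Consider points $v_\nu\in\supp s_\nu\setminus\Pi$, and put $\varrho_\nu=\varrho(v_\nu)\to0$. After passing to a subsequence, $v_\nu$ converges and $s_\nu(v_\nu)\to s$. In a flow box around the limit point, with $\Pi=\{z=0\}$, write the new hypersurface as $r=-h_\nu$. All derivatives of $s_\nu(\varrho_\nu z,t)$ are $O(1/\nu)$ on compact subsets of $\{z\neq0\}$. So $\varrho_\nu^{-2}h_\nu(\varrho_\nu z,t)$ converges there, in $C^\infty$, to $s$ times the quadratic part of $G$. Dilations do not change $D\psi_t$. By \eqref{newcurve}, the Jacobi curves at $v_\nu$ and the pull-backs of $\mathcal L_\nu$ converge in $C^\infty$ to those of the linear system with data $R_s,U_s$.

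The points $v_\nu$ were arbitrary. So, for large $\nu$, the $F_\nu$ are uniformly strongly convex Finsler metrics, and they tend to $F$ in $C^{1,\alpha}$. Their curvatures and the slopes of $\mathcal L_\nu$ are bounded independently of $T_0$, and the twist of $\mathcal L_\nu$ is at most $-\kappa^2/2$ by \eqref{Us}. Proposition \ref{twist} provides $c$ and $C$.

Finally, a closed orbit of $F_\nu$ outside $\Pi$, of period at most $T_0$, must meet $\supp s_\nu$. A sequence of such orbits would yield, after the same dilations, a nonzero periodic Jacobi field for some $R_s$. This is excluded by \eqref{index} and \eqref{Us}.
\end{proof}

Multiplying $F$ by a constant, we arrange that $c=3$. The gap on an orbit of curvature $-\kappa^2\Id$ is $2\kappa$, so $\kappa\ge3/2$. We put $\lambda_0=\kappa$.

\subsection{One flow box}

\begin{lemma}\label{onebox}
Given $C$ and $L$, there is $L_0$ with the following property. Consider an Anosov metric with gap between $3$ and $C$, an injective orbit segment of length $L_0$, and $\varepsilon>0$. Then the segment has a flow box $D\times[0,L_0]$ such that, for any open $D'\subset D$ and compact $K\subset D'$, there are small perturbations supported in $D'\times(0,L_0)$ for which
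\begin{enumerate}
\item the map from the bottom face to the top face is unchanged;
\item $E^u$ and $E^s$, continued into the box by the new flow, have gap at least $3/2$;
\item every orbit over $K$ has an $\varepsilon$-isotropic interval of length $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along the given segment use the chart of \eqref{gap}, normalized by $S(0)=\Id$. Put $V=e^{-2t}S$. Then $V\le V'\le CV$, so
\[
e^t\Id\le V'\le Ce^{Ct}\Id\qquad(t\ge0).
\]
Let $L_1=(m+1)(L+2)$. Take cut-off functions $\chi_0,\dots,\chi_m$ with disjoint supports in $(0,L_1)$, with $\chi_k=1$ on an interval $I_k$ of length $L+1$. On $[0,L_1]$ write $V'=\sum_jc_j(t)u_ju_j^T$, with vectors $u_j$ depending only on $C$ and $L$. Apply Lemma \ref{rankone}(2) to the list in which each $u_j$ is repeated $m+1$ times, to get functions $\beta_{jk}$. The matrix
\[
N(t,\vartheta)=\sum_{j,k}\bigl(\beta_{jk}(\langle u_j,\vartheta\rangle)-1\bigr)\Bigl(\int_0^t\chi_kc_j\Bigr)u_ju_j^T
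\]
is independent of $t\ge L_1$, and is bounded by a constant $N_0(C,L)$. Choose $L_0>L_1+2$ with $e^{L_0-2}\ge2N_0$. Let $\zeta(t)$ fall from $1$ to $0$ on $[L_0-2,L_0-1]$, with $|\zeta'|\le2$. For $r\in[0,1]$ put
\[
\hat V=V+r\zeta N,\qquad\hat S=e^{2t}\hat V .
\]
On $[0,L_1]$ we have
\[
\hat V'=\Bigl(1-r\sum_k\chi_k\Bigr)V'+r\sum_{j,k}\beta_{jk}\chi_kc_j\,u_ju_j^T\ge0,
\]
and $\hat V'\ge0$ afterwards by the choice of $L_0$. Thus $\hat S'\ge2\hat S>0$.

For each $\vartheta$, at most $m$ of the $\beta_{jk}$ are nonzero. So for some $k$ they vanish for all $j$. If $r=1$, then $\hat V$ is constant on this $I_k$, and the curve $\hat S$ has curvature $-\Id$ there.

Let $r(z)$ be a cut-off function supported in $D'$ and equal to $1$ on $K$. Use Lemmas \ref{realize} and \ref{oscillate} to add $e^{2t}r(z)\zeta(t)N(t,\nu\theta)$ to $S$. The function $W$ vanishes near the top face, which gives (1). For small $D$ and large $\nu$, the new curves are close to the compact family $\hat S$, and $E^u,E^s$ are close to the coordinate subspaces. This gives (3) and, by \eqref{gap}, also (2).
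\end{proof}

\subsection{Disjoint flow boxes}

\begin{lemma}\label{marker}
Let $T>0$ and $T_0=3T(2m+1)^2$. Let $\Pi$ be the union of the closed orbits of period at most $T_0$, let $\mathcal U$ be an open cover of $\Sigma\setminus\Pi$, and let $\Sigma_0\subset\Sigma\setminus\Pi$ be compact. There is a compact hypersurface with boundary $W\subset\Sigma\setminus\Pi$, transverse to the flow, such that its return times exceed $T$, each of its components lies in a member of $\mathcal U$, and its interior meets every orbit through $\Sigma_0$.
\end{lemma}

\begin{proof}
Finitely many small compact transverse discs $\Delta$ meet all orbits through $\Sigma_0$. We take each inside an open transverse disc $\Delta^+\subset\Sigma\setminus\Pi$ with no return within time $T_0$. Starting with $W=\emptyset$, we enlarge $W$ so that its interior meets the orbits through one more $\Delta$.

First perturb $W$ so that no orbit segment of length less than $T_0$ meets $\partial W$ more than $2m$ times. This is possible by multi-transversality: the $(2m+1)$-tuples of distinct points on such segments form a family of dimension $4m+1$, while $(\partial W)^{2m+1}$ has codimension $4m+2$. By compactness, the properties already achieved persist.

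Let $\Delta_0$ be the compact set of $v\in\Delta$ such that $\varphi_{(0,T_0)}v$ misses the interior of $W$. Divide $(0,T_0)$ into $2m+1$ blocks, each consisting of $2m+1$ open slots of length $3T$. For $v\in\Delta_0$, every block has a slot during which the orbit misses $W$. Nearby orbits miss $W$ within time $T$ of the centre of that slot.

Using a fine triangulation, cover $\Delta_0$ by the interiors of finitely many small smooth compact domains in $\Delta^+$, divided into $2m+1$ families of pairwise disjoint domains. Move each domain of the $k$-th family by the flow to the centre of a free slot of the $k$-th block, and add it to $W$. Return times still exceed $T$, by the choice of the slots and of $\Delta^+$. If the domains are small enough, each new component lies in a member of $\mathcal U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rooms}]
Take $L_0$ from Lemma \ref{onebox}, put $T=2L_0+2$, and let $T_0$ be as in Lemma \ref{marker}. Perturb $F$ by Lemma \ref{closed}. The orbits in $\Pi$ are now isotropic. They are also hyperbolic, so every other orbit meets the complement $\Sigma_0$ of a small open neighborhood of $\Pi$.

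Apply Lemma \ref{marker} to the cover by the sets $\varphi_{(-1,1)}(D\times\{0\})$, with $D$ as in Lemma \ref{onebox}. Sliding the interiors of the components of $W$ along the flow gives open sets $D'$. The boxes $D'\times[0,L_0]$ are pairwise disjoint and miss $\Pi$. By compactness of $\Sigma_0$, suitable compact sets $K\subset D'$ still meet every orbit outside $\Pi$. Perturb in each box by Lemma \ref{onebox}.

Outside the boxes the orbits are unchanged, so each orbit now has an $\varepsilon$-isotropic interval of length $L$. The bundles $E^u,E^s$ extend to invariant bundles with gap at least $3/2$, and \eqref{sobolev} follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{The induction}

Rescale $F$ and take $\lambda_0$ as in Proposition \ref{rooms}. Let $\varepsilon$ and $L$ be given by Proposition \ref{cell}. Call a compact set $Z\subset\Sigma$ a \emph{defect set} for a metric if
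\begin{enumerate}
\item[(a)] the curvature is negative on the closure of $\Sigma\setminus Z$;
\item[(b)] every orbit segment in $Z$ of length at most $L$ with an endpoint in $\partial Z$ is $\varepsilon$-isotropic;
\item[(c)] for some $c>1$, \eqref{sobolev} holds on every orbit segment in $Z$.
\end{enumerate}
Our aim is to reach a metric with empty defect set.

Perturb $F$ by Proposition \ref{rooms}, with $\varepsilon/2$ and $2L$ in place of $\varepsilon$ and $L$. The points $v$ for which $\varphi_{[-L,L]}v$ is not $\varepsilon/2$-isotropic form a defect set $Z$. It contains no complete orbit and hence, being compact, no half orbit. So each of its points lies on an injective orbit segment with endpoints outside $Z$. We can thus cover $Z$ by compact sets $Z_1,\dots,Z_n$, each inside a flow box whose closed end faces miss $Z$.

Such boxes persist under small perturbations. By induction on $n$, it is enough to find small perturbations with a defect set contained in $Z\setminus Z_1$.

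Let $D\times J$ be the box of $Z_1$, and take a compact $K\subset D$ with $Z_1\subset\operatorname{int}K\times J$. Let $\chi(t)$ be a cut-off function supported in $\operatorname{int}J$ and equal to $1$ near all times at which the box meets $Z$. Let $\Phi_s(z,t)$ solve \eqref{jacobi} with curvature
\[
R_s=(1-s\chi)R-s\chi\Id
\]
and with the same initial value as the map $\Phi_0$ belonging to $\ell(z,\cdot)$. Then $g_s=\Phi_0^{-1}\Phi_s$ is a family as in Lemma \ref{walls}, and $\ell_s$ has curvature $R_s$.

Fix $z\in K$, and consider the components of $\{t:(z,t)\in Z\}$ of length at least $2L$. There are finitely many. On each of them the path $\ell_s(z,\cdot)$ is removable, by (b), (c) and Proposition \ref{cell}. Outside their interiors $R<0$, by (a) and (b), so $R_s<0$ there for all $s$. Curvature is local, and the perturbations over different components have disjoint supports. Hence the path is removable on $J$.

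Apply Lemma \ref{fragment}, and put $Z'=Z\setminus(\Omega\times J)$, using the new flow box. For a small enough perturbation, $Z'\subset Z\setminus Z_1$. We check that $Z'$ is a defect set when $\delta$ and the perturbation are small.

The curvature is negative on $\overline\Omega\times J$. Over $z\notin\Omega$, the new orbit is close to the old one and its curvature is close to some $R_s$. Since $R<0$ implies $R_s<0$, (a) holds.

An orbit segment in $Z'$ cannot cross an end face of the box. So it is either unaffected, or it lies over some $z\notin\Omega$. As $\delta$ and the perturbation tend to zero, segments of the second kind subconverge to old segments in $Z$. Their curvatures converge uniformly to $(1-s)R-s\Id$, with $s$ \emph{constant} along the segment. This interpolation preserves $\varepsilon$-isotropy, and it preserves \eqref{sobolev} with constant $\min(c,2)$. By compactness, (c) persists, and so does (b) for endpoints in $\partial Z$. Any other point of $\partial Z'$ lies over $\partial\Omega$. There $s=1$, so the curvature along the segment is close to $-\Id$. This proves (b) and completes the induction. Undoing the rescaling gives the first assertion of the theorem.

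\subsection{The reversible case}

Let $F$ be reversible, and let $\iota$ be the antipodal map of $\Sigma$. It reverses the flow and has no fixed point, so it maps no orbit to itself. In Lemma \ref{closed} we take $G$ and $\varrho$ invariant under $\iota$.

The proof of Lemma \ref{marker} does not use a global orientation of the orbits, so it applies in $\Sigma/\iota$. Lift each component of $W$ to $\Sigma$. As $T=2L_0+2$, the resulting boxes and their images under $\iota$ are pairwise disjoint. In the induction the set $Z$ is invariant, and we take each box thin enough to be disjoint from its image.

Whenever we perturb in a box, we make the symmetric perturbation in its image, and in the induction we remove both $\Omega\times J$ and its image from $Z$. The conditions used are invariant under $\iota$, which exchanges $E^u$ and $E^s$. So the proof goes through with reversible metrics. \qed

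\medskip

Corollary \ref{cor} follows from Theorem \ref{main} and Proposition \ref{twist}. For its ``only if'' part, take $U=0$ in that proposition.

\subsection{Sharpness}

\begin{proposition}\label{sharp}
A smooth Finsler metric that is a $C^2$ limit of metrics of nonpositive flag curvature has nonpositive flag curvature.
\end{proposition}

\begin{proof}
Solutions of \eqref{jacobi} satisfy $(|x|^2)''=2|x'|^2-2\langle Rx,x\rangle$. So $R\le0$ if and only if $|x|^2$ is convex for every solution. Under $C^2$ convergence of the metrics, the fundamental tensors converge uniformly and the co-geodesic vector fields converge in $C^1$. Hence the functions $|x|^2$ converge uniformly on compact intervals, and their limits are convex.
\end{proof}

\end{document}
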